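# Reinforced Random Walks Are Recurrent up to the Tree Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** The edge-reinforced random walk and the vertex-reinforced jump process are recurrent on every graph of maximum degree $\Delta$ when the reinforcement is strong enough. The exact threshold is known on the $\Delta$-regular tree, but the available criteria for general graphs stop short of it. We prove that both processes are recurrent on all graphs of maximum degree $\Delta$ whenever they are recurrent on the $\Delta$-regular tree, including at the critical point. This follows from a comparison that holds for every locally finite graph and all weights: the time that the jump process spends at its starting vertex stochastically dominates the corresponding time on the tree of self-avoiding walks, and hence on the universal cover. The main new tool is a correlation inequality that splits the starting vertex among its edges.

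## 1 Introduction

The recurrence of reinforced walks has been studied since Coppersmith and Diaconis [CD86] introduced the *edge-reinforced random walk* (ERRW). Let $G$ be a connected, locally finite simple graph with at least one edge, and give each edge $e$ an initial weight $a_e>0$. The walk starts at a vertex $o$. At each step it crosses an incident edge chosen with probability proportional to its current weight, and that weight increases by one.

The *vertex-reinforced jump process* (VRJP) [DV02] is a continuous-time relative with fixed edge weights $W_e$. It jumps from $x$ to $y$ at rate $W_{xy}L_y(t)$, where $L_y(t)$ is one plus the time spent at $y$ so far. We call either process *recurrent* if it almost surely returns to $o$ infinitely often.

Both processes are well understood on trees, where they are walks in environments with independent local data. Put
$$
I(w)=\sqrt{\frac{w}{2\pi}}\int_{\mathbb R}e^{-w(\cosh t-1)}\,dt,
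\qquad
J(a)=\frac{\Gamma(\frac a2+\frac14)^2}{\Gamma(\frac a2)\,\Gamma(\frac a2+\frac12)}.
$$
On the $\Delta$-regular tree, the ERRW with initial weights $a$ has its phase transition at $(\Delta-1)J(a)=1$. This goes back to Pemantle [Pem88]; see also [LP92]. For the VRJP with weights $w$ the transition is at $(\Delta-1)I(w)=1$, as shown by Basdevant and Singh [BS12] after work of Davis and Volkov [DV04].

Cycles destroy this independence. Sabot and Tarrès [ST15] and Angel, Crawford and Kozma [ACK14] proved recurrence on all graphs of maximum degree $\Delta$ for sufficiently small weights. Collevecchio and Zeng [CZ21] gave another proof on $\mathbb Z^d$. The argument of [ST15] uses a path expansion of Disertori and Spencer [DS10]. For the VRJP it requires
$$(\Delta-1)\,I(w)\,e^{(\Delta-2)w}<1,$$
and for the ERRW it likewise pays an extra factor for each edge leaving the path. For large weights both processes are transient on $\mathbb Z^d$, $d\ge3$ [DSZ10, ST15, DST15]. Poudevigne [Pou24] proved that recurrence is monotone in the weights.

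These results leave a natural question. What is the best constant in the recurrence theorem, and is the regular tree the extremal graph? For simple random walk, recurrence passes from the universal cover to the graph by projection. The projection of a reinforced walk, however, does not follow the reinforcement rule of the graph below. For spin systems the analogous question can go either way: the tree is extremal for the hard-core model [Wei06], but not for every model [Sly08].

### 1.1 Our Results

Our main result determines the best constant for every degree.

**Theorem 1.** *Let $\Delta\ge3$, and let $G$ have maximum degree at most $\Delta$.*

1. *If $(\Delta-1)J(a)\le1$, then the ERRW on $G$ with initial weights $a_e\le a$ is recurrent.*
2. *If $(\Delta-1)I(w)\le1$, then the VRJP on $G$ with weights $W_e\le w$ is recurrent.*

*If either condition fails, the corresponding process with constant weights is not recurrent on the $\Delta$-regular tree.*

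For the ERRW the threshold is about $0.233$ when $\Delta=3$. It is asymptotic to $2\sqrt\pi\,\Gamma(1/4)^{-2}/\Delta$ as $\Delta\to\infty$.

We derive Theorem 1 from a comparison that needs no degree bound. Let $\mathcal U$ be the universal cover of $G$, that is, the tree of non-backtracking walks from $o$. Let $\mathcal S\subseteq\mathcal U$ be the tree of self-avoiding walks. Each edge of these trees is a copy of an edge of $G$ and inherits its weight. If the weights of $G$ are independent random variables, each tree edge receives an independent copy. Processes on the trees start at the root. We write $T_G\in(0,\infty]$ for the total time that the VRJP on $G$ spends at its starting vertex, and $\succeq$ for stochastic domination.

**Theorem 2.** *For every $G$ and all independent positive edge weights, possibly deterministic,*
$$T_G\succeq T_{\mathcal S}\succeq T_{\mathcal U}.$$
*For both the VRJP and the ERRW, with arbitrary weights, the probability of infinitely many returns on $G$ is at least that on $\mathcal S$, which is at least that on $\mathcal U$.*

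On a specific graph, the connective constant can therefore replace $\Delta-1$.

**Corollary 3.** *Let $c_n$ be the number of $n$-step self-avoiding walks from $o$. Put $m=J(a)$ for the ERRW with constant weights $a$, and $m=I(w)$ for the VRJP with constant weights $w$. If $\liminf_n c_nm^n=0$, then the process is recurrent.*

We make three remarks on the scope of these results.

- To our knowledge, Theorem 1 is the first recurrence criterion for general graphs that reaches the tree threshold.
- Theorem 2 compares whole distributions. It applies to inhomogeneous weights and unbounded degrees, whatever method is used to analyze the tree.
- We do not locate the critical point of $\mathbb Z^d$, and we do not compare $G$ with covers that contain cycles.

### 1.2 Our Techniques

Stop the VRJP when it reaches a set $A$, and let $f_{G,o}(s)$ be the probability that it has spent time at least $s$ at $o$. On a tree this function satisfies a recursion $f_{G,o}=\prod_{v\sim o}\Lambda_{ov}f_{G-o,v}$, where each $\Lambda_{ov}$ is a Markov operator. This is the branching structure of local times used in [DV04, BS12]. Our main step is to show that on every graph
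$$
f_{G,o}\ \ge\ \prod_{v\sim o}\Lambda_{ov}f_{G-o,v}. \tag{1}
$$
Iterating (1) unfolds $G$ into its tree of self-avoiding walks, as in the work of Godsil [God81] and Weitz [Wei06].

To prove (1), we remove vertices one at a time. Removing $x$ adds $gW_{xy}W_{xz}$ to the weight of each pair $\{y,z\}$, where $g$ is an inverse Gaussian variable. This is the one-vertex case of a conditioning property found by Sabot and Zeng [SZ19] and by Letac and Wesołowski [LW20]. Its interpretation as a restriction of the VRJP is due to Disertori, Merkl and Rolles [DMR24]. We use two features of it.

- All the new weights are increasing functions of the *same* variable $g$.
- The variable $g$ becomes stochastically smaller when the total weight at $x$ increases.

The first feature gives positive correlation between the contributions of different edges at $o$. The second lets us consider each of these edges without the others.

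Both steps require that the time at $o$ be stochastically decreasing in each weight. Poudevigne's theorem [Pou24] is a convex ordering of the mixing field, so we prove the form that we need. As in [Pou24], we first remove everything except the terminals and the endpoints of one edge. We then reduce the remaining four-vertex network to a path.

## 2 Preliminaries and the Recursion

**Networks and local times.** A *network* is a vertex set $V$ with symmetric weights $W_{xy}\ge0$ and $W_{xx}=0$, whose positive weights form a locally finite graph. We write $W_x=\sum_yW_{xy}$. On an infinite network, the VRJP is run up to the limit of its jump times.

For $A\subseteq V$, let $T^A$ be the time spent at $o$ before hitting $A$. On a finite network we put
$$F_s(W)=\Pr[T^A\ge s],\qquad s\ge0.$$
If $o\in A$, this equals $\mathbf 1\{s=0\}$. If $o\notin A$, we merge $A$ into one vertex $\delta$, with $W_{x\delta}=\sum_{y\in A}W_{xy}$. This leaves $F_s$ unchanged, since $L_y=1$ on $A$ until $A$ is hit. When $A$ is empty, $\delta$ is isolated.

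For a graph $G$, let $A_n$ be the sphere of radius $n$ around $o$. The process stopped at $A_n$ sees only a finite ball, and
$$
T^{A_n}\uparrow T_G\qquad\text{as }n\to\infty. \tag{2}
$$

**The mixture representations.** We use two published results.

**Theorem 4** ([ST15])**.** *The ERRW with initial weights $(a_e)$ has the law of the sequence of vertices visited by a VRJP with independent weights $W_e\sim\mathrm{Gamma}(a_e,1)$.*

**Theorem 5** ([ST15, STZ17])**.** *Let $(V,W)$ be a finite connected network. On symmetric matrices $H$ with $H_{xy}=-W_{xy}$ for $x\ne y$, the formula*
$$
\nu_W(dH)=\mathbf 1\{H\text{ positive definite}\}\,
\frac{e^{-\langle\mathbf 1,H\mathbf 1\rangle/2}}{\sqrt{(2\pi)^{|V|}\det H}}\prod_{x\in V}dH_{xx}
$$
*defines a probability measure. Reparametrize the VRJP from $o$ by the clock $\sum_x(L_x^2-1)$. The resulting process is a mixture of Markov jump processes: given $H\sim\nu_W$, it jumps from $x$ to $y$ at rate $\frac12W_{xy}R_{oy}/R_{ox}$, where $R=H^{-1}$.*

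In the notation of [STZ17], $H_{xx}=2\beta_x$. All entries of $R$ are positive, so these Markov processes are irreducible. Thus the VRJP on any finite network spends infinite time at $o$. In particular, $F_s(W)=1$ if $o$ and $\delta$ lie in different components.

**Inverse Gaussian laws.** For $c\ge0$, let $\rho_c$ be the law of the first time that a Brownian motion with drift $c$, started at $0$, reaches $1$. Its density and Laplace transform are
$$
\rho_c(dg)=\frac{1}{\sqrt{2\pi g^3}}\exp\Big(-\frac1{2g}+c-\frac{c^2g}2\Big)dg,
\qquad
\int e^{-\lambda g}\rho_c(dg)=e^{\,c-\sqrt{c^2+2\lambda}}. \tag{3}
$$
Using the same Brownian motion for all drifts shows that $\rho_c$ is stochastically decreasing in $c$.

**Recursion.** For $x\in V$ and $g>0$, define a network on $V\setminus\{x\}$ by
$$
W^{x,g}_{yz}=W_{yz}+gW_{xy}W_{xz}\qquad(y\ne z).
$$
The next two lemmas are the forms of the restriction property [SZ19, LW20, DMR24] that we need. We include their proofs.

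**Lemma 6.** *Let $W$ be finite and connected, with at least two vertices. Let $H\sim\nu_W$, and let $H'$ be the Schur complement of the entry $H_{xx}$. Then $g=1/H_{xx}$ has law $\rho_{W_x}$. Given $g$, the matrix $H'$ has law $\nu_{W^{x,g}}$.*

*Proof.* Write $h=H_{xx}$, so that $H'_{yz}=H_{yz}-W_{xy}W_{xz}/h$. The matrix $H$ is positive definite exactly when $h>0$ and $H'$ is positive definite. Moreover,
$$
\det H=h\det H',\qquad
\langle\mathbf 1,H\mathbf 1\rangle=\frac{(h-W_x)^2}{h}+\langle\mathbf 1,H'\mathbf 1\rangle .
$$
For fixed $h$, the diagonal of $H'$ is a translate of the remaining diagonal of $H$. Hence $\nu_W$ factors as
$$(2\pi h)^{-1/2}e^{-(h-W_x)^2/(2h)}\,dh\ \nu_{W^{x,1/h}}(dH').$$
Substituting $g=1/h$ gives the claim. ∎

**Lemma 7.** *If $V=\{o,\delta\}$, then $F_s(W)=e^{-sW_{o\delta}}$. For every finite network and every $x\notin\{o,\delta\}$,*
$$
F_s(W)=\int F_s(W^{x,g})\,\rho_{W_x}(dg). \tag{4}
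$$

*Proof.* On two vertices, the first jump occurs at rate $W_{o\delta}$. This gives the first claim.

Passing to $W^{x,g}$ preserves connectivity among the remaining vertices. So (4) is immediate if $x$ or $\delta$ lies outside the component of $o$. Since $F_s$ depends only on that component, we may assume that $W$ is connected.

Fix $H$, let $\mathcal L$ be the generator in Theorem 5, and put $r(y)=R_{\delta y}/R_{oy}$. Since $R=H^{-1}$, we have $\sum_zW_{yz}R_{uz}=H_{yy}R_{uy}-\mathbf 1\{y=u\}$ for all $u,y$. Therefore
$$
\mathcal Lr(y)=\frac{r(o)\mathbf 1\{y=o\}-\mathbf 1\{y=\delta\}}{2R_{oy}}.
$$
Positive definiteness gives $r(\delta)>r(o)$. The probability of reaching $\delta$ before $o$ from $y$ is thus $(r(y)-r(o))/(r(\delta)-r(o))$. It follows that the time the Markov process spends at $o$ before hitting $\delta$ is exponential with rate
$$
\kappa(H)=\frac{\mathcal Lr(o)}{r(\delta)-r(o)}=\frac{r(o)}{2R_{oo}\,(r(\delta)-r(o))}.
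$$
Time $s$ at $o$ for the VRJP corresponds to time $s^2+2s$ at $o$ in the new clock. Hence $F_s(W)=\mathbf E\,e^{-(s^2+2s)\kappa(H)}$.

The rate $\kappa(H)$ depends only on $R_{oo}$, $R_{o\delta}$ and $R_{\delta\delta}$. The inverse of $H'$ is the restriction of $R$ to $V\setminus\{x\}$, so $\kappa(H)=\kappa(H')$. Now apply Lemma 6. ∎

To *eliminate* $x$ means to sample $g\sim\rho_{W_x}$ and replace $W$ by $W^{x,g}$. Eliminating all vertices other than $o$ and $\delta$, in any order, leaves one edge with a random weight $X$. We call $X$ the *effective weight*. By Lemma 7,
$$
F_s(W)=\mathbf E\,e^{-sX}. \tag{5}
$$
In particular, $F_s$ is continuous in $s$ when $o\notin A$. For a path $o,x,\delta$ with weights $\alpha,\beta$, we have $X=g\alpha\beta$ with $g\sim\rho_{\alpha+\beta}$. By (3), $F_s$ then equals
$$
\varphi_s(\alpha,\beta)=\exp\Big(\alpha+\beta-\sqrt{(\alpha+\beta)^2+2s\alpha\beta}\Big). \tag{6}
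$$

We end this section by relating time to returns.

**Lemma 8.** *For positive weights on $G$, almost surely $T_G=\infty$ if and only if the VRJP visits $o$ infinitely often.*

*Proof.* We may condition on the weights. If $G$ is finite, both events have probability one, so let $G$ be infinite. The jump rate from $o$ is at least $W_o>0$. Hence finitely many visits give $T_G<\infty$.

For the converse, apply Theorem 5 to the ball of radius $n\ge1$, with $A_n$ merged into $\delta$. Given $H$, the holding times at $o$ are independent exponentials of rate $\frac12(H_{oo}-1/R_{oo})\le\frac12H_{oo}$. Let $E_k$ be a sum of $k$ independent standard exponentials, independent of $H$. Then
$$
\Pr[\text{at least $k$ visits to $o$ before }A_n,\ T^{A_n}\le s]
\le\Pr\big[E_k\le\tfrac12(s^2+2s)H_{oo}\big].
$$
By Lemma 6, the law of $H_{oo}$ does not depend on $n$. Let $n\to\infty$ and then $k\to\infty$. We find that infinitely many visits together with $T_G\le s$ has probability zero, for every $s$. ∎

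## 3 The Computation Tree

In this section $G$ is a finite graph, not necessarily connected, with independent random weights and an absorbing set $A$. We write $f_{G,o}(s)=\mathbf E\,F_s(W)$.

Run the VRJP from $o$ on a single edge $ov$ of weight $\alpha$. Let $K_{s,\alpha}$ be the law of the time spent at $v$ at the moment when the time at $o$ reaches $s$. This is a probability measure on $[0,\infty)$, and $K_{s,\alpha}(\{0\})=e^{-s\alpha}$. Adding an edge $v\delta$ of weight $\beta$ kills this process at the constant rate $\beta$ while it is at $v$. Hence
$$
\varphi_s(\alpha,\beta)=\int e^{-\beta t}\,K_{s,\alpha}(dt). \tag{7}
$$
For an edge $e$, define
$$
(\Lambda_ef)(s)=\mathbf E\int f(t)\,K_{s,W_e}(dt).
$$
This operator preserves pointwise inequalities.

**Proposition 9.** *If $o\notin A$ has a single neighbor $v$, then $f_{G,o}=\Lambda_{ov}f_{G-o,v}$.*

*Proof.* If $v\in A$, both sides equal $\mathbf E\,e^{-sW_{ov}}$. Otherwise, eliminate all vertices except $o,v,\delta$. No eliminated vertex is ever adjacent to $o$. We obtain a path with weights $W_{ov}$ and $X$, where $X$ is the effective weight between $v$ and $\delta$ in $G-o$. The variable $X$ is independent of $W_{ov}$. By (5) and (7),
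$$
f_{G,o}(s)=\mathbf E\,\varphi_s(W_{ov},X)=\mathbf E\int f_{G-o,v}(t)\,K_{s,W_{ov}}(dt).\qquad∎
$$

**Proposition 10.** *If $G$ is a tree and $o\notin A$, then $f_{G,o}=\prod_{v\sim o}\Lambda_{ov}f_{G-o,v}$.*

*Proof.* After $A$ is merged, the branches at $o$ share only $o$ and $\delta$. Eliminating a vertex of one branch does not change the weights at any other branch's vertices outside $\{o,\delta\}$. The effective weight is therefore the sum of the independent effective weights of the branches. Apply (5), and then Proposition 9 to each branch. ∎

The *computation tree* $\mathcal S(G,o,A)$ consists of the self-avoiding walks from $o$ that have no vertex in $A$, except possibly the last. Its absorbing vertices are the walks that end in $A$. Its edges carry independent copies of the corresponding weights of $G$. The following lemma is the finite form of Theorem 2. We prove it in Section 6.

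**Lemma 11.** *For every finite $G$, the time $T^A$ on $G$ stochastically dominates the time spent at the root of $\mathcal S(G,o,A)$ before absorption.*

## 4 Bounds

In this section we prove the two inequalities behind (1). All networks are finite and have deterministic weights and terminals $o\ne\delta$.

**Proposition 12.** *For every $s\ge0$, the function $F_s(W)$ is nonincreasing in each weight $W_e$.*

*Proof.* Eliminate all vertices outside $e\cup\{o,\delta\}$. The pair $e$ contains no eliminated vertex. Thus $W_e$ affects neither the laws of the sampled variables nor the amounts added to the weights. Conditioning on these amounts, we may assume that $V=e\cup\{o,\delta\}$. We distinguish three cases.

*Case 1: $e=\{o,\delta\}$.* Here $F_s=e^{-sW_e}$.

*Case 2: $e=\{o,x\}$ or $e=\{x,\delta\}$, with $x\notin\{o,\delta\}$.* Here $F_s=e^{-sW_{o\delta}}\varphi_s(W_{ox},W_{x\delta})$. The function $\varphi_s$ is nonincreasing in its second argument by (7), and it is symmetric by (6).

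*Case 3: $e=\{x,y\}$, with $x,y\notin\{o,\delta\}$.* Put $w=W_{xy}$. For $z\in\{x,y\}$ write
$$p_z=(\alpha_z,\beta_z)=(W_{oz},W_{z\delta}),\qquad c_z=\alpha_z+\beta_z.$$
Consider the bilinear form
$$
B\big((\alpha,\beta),(\alpha',\beta')\big)=\alpha\alpha'+\beta\beta'+(1+s)(\alpha\beta'+\alpha'\beta),
$$
and let $Q_{zz'}=B(p_z,p_{z'})$ be the Gram matrix of $p_x,p_y$. The expression under the square root in (6) is $B(p,p)$ for $p=(\alpha,\beta)$.

Eliminating $y$ adds $g\alpha_y\beta_y$ to $W_{o\delta}$ and replaces $p_x$ by $p_x+gwp_y$, where $g\sim\rho_{w+c_y}$. Hence
$$
F_s=e^{-sW_{o\delta}}\int
\exp\Big(-sg\alpha_y\beta_y+c_x+gwc_y-\sqrt{Q_{xx}+2gwQ_{xy}+g^2w^2Q_{yy}}\Big)\rho_{w+c_y}(dg).
$$
By (3), we have $\rho_{w+c_y}(dg)=\exp(c_y-gwc_y-gc_y^2/2)\,\rho_w(dg)$. Also $Q_{yy}=c_y^2+2s\alpha_y\beta_y$. Therefore
$$
F_s=e^{c_x+c_y-sW_{o\delta}}\,\Psi(w;Q), \tag{8}
$$
where
$$
\Psi(w;Q)=\int\exp\Big(-\frac{gQ_{yy}}2-\sqrt{Q_{xx}+2gwQ_{xy}+g^2w^2Q_{yy}}\Big)\rho_w(dg).
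$$
The function $\Psi$ depends on $s,p_x,p_y$ only through $Q$. We now realize the same $Q$ on a path.

The matrix of $B$ has determinant $1-(1+s)^2\le0$, so $\det Q\le0$. The entries of $Q$ are nonnegative. Put $\alpha=\sqrt{Q_{xx}}$ and $\beta=\sqrt{Q_{yy}}$. Then
$$Q_{xy}=(1+s')\alpha\beta\qquad\text{for some }s'\ge0.$$
If $\alpha\beta=0$, this holds with $s'=0$, because then $p_x=0$ or $p_y=0$. The numbers $\alpha,\beta,s'$ do not depend on $w$.

Let $P(\alpha,w,\beta)$ be the path $o,x,y,\delta$ with these three weights in order. At parameter $s'$, its Gram matrix is $Q$. Applying (8) to it gives
$$
\Psi(w;Q)=e^{-\alpha-\beta}F_{s'}\big(P(\alpha,w,\beta)\big).
$$
Eliminating $y$ from this path produces an edge $x\delta$ of weight $gw\beta$, with $g\sim\rho_{w+\beta}$. The law of this weight is symmetric in $w$ and $\beta$, so
$$F_{s'}\big(P(\alpha,w,\beta)\big)=F_{s'}\big(P(\alpha,\beta,w)\big).$$
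On the right, $w$ is the weight of an edge at $\delta$. The initial reduction and Case 2 show that this quantity is nonincreasing in $w$. By (8), so is $F_s$. ∎

Next we separate the weights at the starting vertex. Write $W=(\eta,U)$, where $\eta_y=W_{oy}$ for $y\ne o$, and $U$ is the restriction of $W$ to $V\setminus\{o\}$.

**Theorem 13.** *If $\eta=\eta^1+\dots+\eta^k$ with all $\eta^i\ge0$, then for every $s\ge0$,*
$$
F_s(\eta,U)\ \ge\ \prod_{i=1}^kF_s(\eta^i,U).
$$

*Proof.* We use induction on $|V|$. If $V=\{o,\delta\}$, both sides equal $e^{-s\eta_\delta}$.

Otherwise choose $x\notin\{o,\delta\}$ and put $c=\sum_{y\ne o}U_{xy}$. For distinct $y,z\notin\{o,x\}$, define
$$
U_{yz}(g)=U_{yz}+gU_{xy}U_{xz},\qquad
\eta^i_y(g)=\eta^i_y+g\,\eta^i_xU_{xy}.
$$
Eliminating $x$ from $(\eta^i,U)$ gives $(\eta^i(g),U(g))$ with $g\sim\rho_{c+\eta^i_x}$. Eliminating $x$ from $(\eta,U)$ gives $(\sum_i\eta^i(g),U(g))$ with $g\sim\rho_{c+\eta_x}$.

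Let $h_i(g)=F_s(\eta^i(g),U(g))$. All the weights are nondecreasing in $g$. By Proposition 12, each $h_i$ is nonincreasing, and it is nonnegative. Thus
$$
\begin{aligned}
F_s(\eta,U)
&\ge\int\prod_ih_i\,d\rho_{c+\eta_x}
\ \ge\ \prod_i\int h_i\,d\rho_{c+\eta_x}\\
&\ge\prod_i\int h_i\,d\rho_{c+\eta^i_x}
\ =\ \prod_iF_s(\eta^i,U).
\end{aligned}
$$
The first inequality uses (4) and the induction hypothesis. The second is Chebyshev's inequality for nonincreasing functions of one variable, applied $k-1$ times. The third holds because $\eta_x\ge\eta^i_x$, so that $\rho_{c+\eta_x}$ is stochastically smaller than $\rho_{c+\eta^i_x}$. The final equality is (4). ∎

## 5 Decay on Trees

In this section the weights are independent copies of a variable $W$, which is either a constant $w$ or has law $\mathrm{Gamma}(a,1)$. We write $\Lambda$ for the common operator $\Lambda_e$.

Given $W$, sample $g\sim\rho_W$ and put $M=Wg$. By (3), the conditional density of $\log M$ is
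$$
\sqrt{\frac W{2\pi}}\;e^{-t/2}\,e^{-W(\cosh t-1)}. \tag{9}
$$
Let $m=\mathbf E\sqrt M=\mathbf E\,I(W)$. For constant weights, $m=I(w)$. For gamma weights,
$$
m=\frac{\Gamma(a+\frac12)}{\sqrt{2\pi}\,\Gamma(a)}\int_{\mathbb R}(\cosh t)^{-a-1/2}\,dt=J(a).
$$
Here we used $\int_{\mathbb R}(\cosh t)^{-p}dt=\sqrt\pi\,\Gamma(\frac p2)/\Gamma(\frac{p+1}2)$ and the duplication formula.

**Theorem 14.** *On the $\Delta$-regular tree with $\Delta\ge3$, the total time at the root is almost surely infinite if and only if $(\Delta-1)m\le1$.*

This threshold is known [Pem88, LP92, BS12]. We give a proof that covers both processes and the critical case, and that also supplies the estimate for Corollary 3. Like those works and [DS10], it uses a moment of order $1/2$. We choose the potential
$$
\Phi(f)=\frac1{2\sqrt\pi}\int_0^\infty(1-f(s))\,s^{-3/2}\,ds .
$$
If $f(s)=\mathbf E\,e^{-sX}$, then $\Phi(f)=\mathbf E\sqrt X$. Since $1-e^{-u}\le\sqrt u$, such an $f$ satisfies
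$$
1-f(s)\le\sqrt s\;\Phi(f). \tag{10}
$$
For functions with values in $[0,1]$ we also have $\Phi(\prod_if_i)\le\sum_i\Phi(f_i)$.

**Lemma 15.** *If $f$ is the Laplace transform of a nonnegative random variable, then $\Phi(\Lambda f)\le m\,\Phi(f)$. If a rooted tree has $N$ vertices in generation $n\ge1$, and this generation is absorbing, then its root function satisfies*
$$\Phi(f)\le N\,m^{n-1}\,\mathbf E\sqrt W.$$

*Proof.* Let $f(s)=\mathbf E\,e^{-sX}$, with $X$ independent of $W$. By (6) and (7), $\Lambda f$ is the Laplace transform of $gWX$, where $g\sim\rho_{W+X}$. This law is stochastically smaller than $\rho_W$. Therefore
$$\Phi(\Lambda f)=\mathbf E\sqrt{gWX}\le\mathbf E\sqrt M\;\mathbf E\sqrt X=m\,\Phi(f).$$
For the second claim, when $n=1$ we have $f(s)=(\mathbf E\,e^{-sW})^N$, so $\Phi(f)\le N\,\mathbf E\sqrt W$. The inductive step follows from Proposition 10, the subadditivity of $\Phi$, and the first claim. ∎

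*Proof of Theorem 14.* Put $b=\Delta-1\ge2$. Let $f_n$ be the root function of the $b$-ary tree with generation $n$ absorbing. Then
$$f_0(s)=\mathbf 1\{s=0\},\qquad f_{n+1}=(\Lambda f_n)^b.$$
The functions $f_n$ increase to a limit $f$, and $f=(\Lambda f)^b$. By (2) and Proposition 10, the total time $T$ at the root of the $\Delta$-regular tree satisfies
$$
\Pr[T>s]=(\Lambda f(s))^\Delta=f(s)^{\Delta/b}. \tag{11}
$$

*Case 1: $bm\le1$.* Lemma 15 shows that $\Phi(f_1)$ and $\Phi(\Lambda f_1)$ are finite. By dominated convergence, the inequality $\Phi(\Lambda f_n)\le m\Phi(f_n)$ passes to $f$. Thus
$$
\Phi(f)=\Phi\big((\Lambda f)^b\big)\le b\,\Phi(\Lambda f)\le bm\,\Phi(f)\le\Phi(f)<\infty .
$$
Equality holds throughout. Since $1-y^b<b(1-y)$ for $0\le y<1$, we get $\Lambda f=1$ almost everywhere. By (11), $T=\infty$ almost surely.

*Case 2: $bm>1$.* We use the standard embedded branching process argument. Let $M_1,M_2,\dots$ be independent copies of $M$, and put $S_k=\sum_{i\le k}\log M_i$. Tilt the law of each $M_i$ by $\sqrt{M_i}/m$, and denote the tilted law by a tilde. By (9), the tilted increments have a symmetric density with finite mean. Hence $\widetilde{\Pr}[0<S_k\le\varepsilon k]\to1/2$ for every $\varepsilon>0$. For large $k$,
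$$
b^k\Pr[S_k>0]=(bm)^k\,\widetilde{\mathbf E}\big[e^{-S_k/2};\,S_k>0\big]\ge\tfrac13\big(bm\,e^{-\varepsilon/2}\big)^k .
$$
We can therefore fix $k$ with $b^k\Pr[S_k>0]>2$.

Attach values $\xi_v$ to the $b$-ary tree as follows. The root has value $s$. Given the value of a vertex, the values of its children are sampled independently from the kernel of $\Lambda$. Iterating the recursion gives
$$f_{n+k}(s)=\mathbf E\prod_{|v|=k}f_n(\xi_v).$$
As $s\to\infty$, we have $\varphi_s(\alpha,\lambda/s)\to\exp(\alpha-\sqrt{\alpha^2+2\alpha\lambda})$. By (3) and (7), the value of a child of the root, divided by $s$, converges in law to $M$. Since $M>0$, induction shows that $\xi_v/s$ converges in law to $M_1\cdots M_k$ when $|v|=k$.

Let $N$ count the vertices in generation $k$ with $\xi_v>s$. By the choice of $k$, there is $s_0>0$ such that $\mathbf EN\ge2$ for all $s\ge s_0$. Put $p=b^{-2k}$. If $f_n\le1-p$ on $[s_0,\infty)$, then for $s\ge s_0$,
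$$
f_{n+k}(s)\le\mathbf E(1-p)^N\le1-p\,\mathbf EN+p^2b^{2k}\le1-p .
$$
The hypothesis holds for $n=0$. Hence $f(s_0)\le1-p$, and (11) gives $\Pr[T<\infty]>0$. ∎

## 6 Proof of the Main Theorems

We first prove the finite comparison.

*Proof of Lemma 11.* We use induction on the number of vertices of $G$. If $o\in A$, both times are zero. If $o\notin A$ is isolated, both are infinite.

Otherwise, for each neighbor $v$ of $o$, let $W^{(v)}$ be obtained from $W$ by deleting all edges at $o$ except $ov$. Theorem 13, applied after merging $A$, gives
$$F_s(W)\ge\prod_{v\sim o}F_s(W^{(v)}).$$
By Proposition 12, each factor is a nonnegative, nonincreasing function of the independent edge weights. Harris's inequality [Har60] states that such functions are positively correlated. Together with Proposition 9, this yields
$$
f_{G,o}(s)\ge\prod_{v\sim o}\mathbf E\,F_s(W^{(v)})=\prod_{v\sim o}(\Lambda_{ov}f_{G-o,v})(s),
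$$
which is (1).

The subtree of $\mathcal S(G,o,A)$ below the walk $(o,v)$ is $\mathcal S(G-o,v,A)$. By the induction hypothesis, its root function is at most $f_{G-o,v}$. The operators $\Lambda_{ov}$ preserve this inequality. By Proposition 10, the right side of (1) is therefore at least the root function of $\mathcal S(G,o,A)$. ∎

We also need Proposition 12 on infinite graphs. Apply it to the balls of the larger graph and use (2). It follows that decreasing weights, or deleting edges, stochastically increases the total time at the starting vertex. The same holds for random weights that can be coupled monotonically.

*Proof of Theorem 2.* Apply Lemma 11 to the ball of radius $n$ in $G$, with absorbing set $A_n$. The process on the computation tree is the process on $\mathcal S$, stopped when it first reaches a walk ending in $A_n$. Such walks have length at least $n$. As $n\to\infty$, the stopped times at the root therefore increase to $T_{\mathcal S}$. Together with (2), this gives $T_G\succeq T_{\mathcal S}$. Since $\mathcal S$ is a subtree of $\mathcal U$, monotonicity gives $T_{\mathcal S}\succeq T_{\mathcal U}$.

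In particular, the probabilities that these times are infinite are ordered in the same way. By Lemma 8, they are the probabilities of infinitely many returns. Deterministic weights give the statement for the VRJP. Independent weights $W_e\sim\mathrm{Gamma}(a_e,1)$ give the statement for the ERRW, by Theorem 4 applied to $G$, $\mathcal S$ and $\mathcal U$. ∎

*Proof of Corollary 3.* Take the weights of Section 5. The tree $\mathcal S$ has $c_n$ vertices in generation $n$. By Theorem 2, Lemma 15 and (10),
$$
\Pr[T_G<s]\le\Pr[T_{\mathcal S}<s]\le\sqrt s\;c_n\,m^{n-1}\,\mathbf E\sqrt W
$$
for all $s>0$ and $n\ge1$. Hence $T_G=\infty$ almost surely. Lemma 8 and Theorem 4 give recurrence. ∎

*Proof of Theorem 1.* The tree $\mathcal S$ embeds in the $\Delta$-regular tree. For the VRJP its weights are at most $w$. For the ERRW they are independent and stochastically at most $\mathrm{Gamma}(a,1)$. By Theorem 2 and monotonicity, $T_G$ dominates the total time at the root of the regular tree with the weights of Section 5.

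If $(\Delta-1)m\le1$, that time is almost surely infinite by Theorem 14. Lemma 8 and Theorem 4 then give recurrence on $G$. If $(\Delta-1)m>1$, the same three results show that the process on the regular tree is not recurrent. ∎

## References

[ACK14] O. Angel, N. Crawford and G. Kozma. Localization for linearly edge reinforced random walks. *Duke Math. J.* 163, 2014.

[BS12] A.-L. Basdevant and A. Singh. Continuous-time vertex reinforced jump processes on Galton–Watson trees. *Ann. Appl. Probab.* 22, 2012.

[CD86] D. Coppersmith and P. Diaconis. Random walk with reinforcement. Unpublished manuscript, 1986.

[CZ21] A. Collevecchio and X. Zeng. A note on recurrence of the vertex reinforced jump process and fractional moments localization. *Electron. J. Probab.* 26, 2021.

[DMR24] M. Disertori, F. Merkl and S. W. W. Rolles. Restrictions of some reinforced processes to subgraphs. arXiv preprint, 2024.

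[DS10] M. Disertori and T. Spencer. Anderson localization for a supersymmetric sigma model. *Comm. Math. Phys.* 300, 2010.

[DST15] M. Disertori, C. Sabot and P. Tarrès. Transience of edge-reinforced random walk. *Comm. Math. Phys.* 339, 2015.

[DSZ10] M. Disertori, T. Spencer and M. R. Zirnbauer. Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model. *Comm. Math. Phys.* 300, 2010.

[DV02] B. Davis and S. Volkov. Continuous time vertex-reinforced jump processes. *Probab. Theory Related Fields* 123, 2002.

[DV04] B. Davis and S. Volkov. Vertex-reinforced jump processes on trees and finite graphs. *Probab. Theory Related Fields* 128, 2004.

[God81] C. D. Godsil. Matchings and walks in graphs. *J. Graph Theory* 5, 1981.

[Har60] T. E. Harris. A lower bound for the critical probability in a certain percolation process. *Proc. Cambridge Philos. Soc.* 56, 1960.

[LP92] R. Lyons and R. Pemantle. Random walk in a random environment and first-passage percolation on trees. *Ann. Probab.* 20, 1992.

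[LW20] G. Letac and J. Wesołowski. Multivariate reciprocal inverse Gaussian distributions from the Sabot–Tarrès–Zeng integral. *J. Multivariate Anal.* 175, 2020.

[Pem88] R. Pemantle. Phase transition in reinforced random walk and RWRE on trees. *Ann. Probab.* 16, 1988.

[Pou24] R. Poudevigne-Auboiron. Monotonicity and phase transition for the VRJP and the ERRW. *J. Eur. Math. Soc.* 26, 2024.

[Sly08] A. Sly. Uniqueness thresholds on trees versus graphs. *Ann. Appl. Probab.* 18, 2008.

[ST15] C. Sabot and P. Tarrès. Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. *J. Eur. Math. Soc.* 17, 2015.

[STZ17] C. Sabot, P. Tarrès and X. Zeng. The vertex reinforced jump process and a random Schrödinger operator on finite graphs. *Ann. Probab.* 45, 2017.

[SZ19] C. Sabot and X. Zeng. A random Schrödinger operator associated with the vertex reinforced jump process on infinite graphs. *J. Amer. Math. Soc.* 32, 2019.

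[Wei06] D. Weitz. Counting independent sets up to the tree threshold. In *Proceedings of STOC*, 2006.
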